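\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,enumitem}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Level spacings of critical random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spacings between consecutive eigenvalues of Gaussian random matrices at the Anderson transition. For the critical ultrametric ensemble, at every coupling, we prove the hybrid law predicted by Shklovskii, Shapiro, Sears, Lambrianides and Shore. The proportion of spacings smaller than $s$ is of order $s^{\beta+1}$ for small $s$, as for Wigner matrices. The proportion of spacings larger than $s$ lies between $e^{-Cs}$ and $e^{-cs}$ for large $s$, as for independent points. For critical power-law random band matrices we obtain the same bounds, except for a power of $\log N$ in the exponent of the lower bound on the tail. As a tool, we show how to open a spectral gap with a block-diagonal perturbation of controlled Hilbert--Schmidt norm.
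\end{abstract}

\maketitle

\section{Introduction}

Two laws describe the spacings between consecutive eigenvalues of a large disordered system, measured in units of their mean. For the Gaussian orthogonal ($\beta=1$) and unitary ($\beta=2$) ensembles, which model metals, the spacing density vanishes like $s^\beta$ at the origin and decays like $e^{-cs^2}$ at infinity. For the Anderson model in the localized regime, the eigenvalues form a Poisson process in the limit \cite{Minami}, and the density is $e^{-s}$.

A third law is expected at the transition between these regimes. Following \cite{AZKS}, Shklovskii, Shapiro, Sears, Lambrianides and Shore \cite{SSSLS} predicted that it is a hybrid of the first two, with Wigner--Dyson repulsion at small $s$ and a simple exponential tail at large $s$. Aronov, Kravtsov and Lerner \cite{AKL} predicted instead a tail $\exp(-cs^\alpha)$ with $1<\alpha<2$. Simulations of the three-dimensional Anderson model gave $\alpha=1.0\pm0.1$ \cite{ZK}, while simulations with long-range hopping gave a coupling-dependent exponent between $1$ and $2$ \cite{Cuevas}. Hybrid laws can be computed in solvable deformations of the invariant ensembles \cite{MNS,Nishigaki}. The exponential tail is not a consequence of intermediate statistics alone: in some of the Lax matrix ensembles of \cite{BGS}, the spacings are bounded.

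There are two standard matrix models with independent entries and an explicitly known critical point. In power-law random band matrices \cite{MFDQS}, the entry $(x,y)$ is a Gaussian variable of size $|x-y|^{-a}$. In the ultrametric ensemble of Fyodorov, Ossipov and Rodriguez \cite{FOR}, $|x-y|$ is replaced by $2^{d(x,y)}$, where $d$ is the dyadic tree distance. Both are critical at $a=1$. Localization lengths of the first model at large bandwidth are studied in \cite{FYY}. For the second, von Soosten and Warzel established the existence of the transition. In the present parametrization, they prove the following.

\begin{thm}[\cite{vSW18}]\label{known}
Consider the real ultrametric ensemble of \cite{vSW18}. If $a>1$, the rescaled eigenvalues converge to a Poisson process at every Lebesgue point of the density of states. If $a<1/2$, the bulk correlation functions agree asymptotically with those of the GOE.
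\end{thm}

This paper is about the critical value $a=1$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues, fix a compact interval $K\subset\R$ of positive length, and define the distribution function of the spacings in $K$ by
\[
F_N(s):=\frac{\E\,\#\{i<N:\ \lambda_i\in K,\ \lambda_{i+1}-\lambda_i\le s/N\}}{\E\,\#\{i<N:\ \lambda_i\in K\}}.
\]
We will see that the density of states is bounded above and below on $K$, so unfolding the spectrum would only change constants. Our main result is the following.

\begin{thm}\label{main}
Let $H$ satisfy assumptions \ref{H1} and \ref{H2} of Section \ref{model}, as both critical models do for all values of their parameters. There are $c,C>0$ and $N_0$ such that, for $N\ge N_0$:
\begin{enumerate}[label=(\arabic*)]
\item\label{m1} $c\,s^{\beta+1}\le F_N(s)\le C\,s^{\beta+1}$ for $N^{-1}\le s\le1$;
\item\label{m2} $1-F_N(s)\le Ce^{-cs}$ for $1\le s\le N$;
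\item\label{m3} for the critical ultrametric ensemble \ref{H3},
\[1-F_N(s)\ge e^{-Cs},\qquad 1\le s\le cN;\]
\item\label{m4} for critical power-law random band matrices \ref{H4},
\[1-F_N(s)\ge e^{-Cs(\log N)^{42}},\qquad 1\le s\le cN(\log N)^{-42}.\]
\end{enumerate}
\end{thm}

By item \ref{m2}, the spacing distributions are tight. In the ultrametric ensemble, every limit point $F$ therefore satisfies
\[
F(s)\asymp s^{\beta+1}\quad(s\to0),\qquad -\log(1-F(s))\asymp s\quad(s\to+\infty).
\]
This is the hybrid law of \cite{SSSLS}, and the tail exponent is $\alpha=1$ at every coupling. The corresponding bounds on the probability that a given interval contains no eigenvalue hold at every fixed energy (Propositions \ref{upper}, \ref{ultra} and \ref{prbm}). To our knowledge, none of the four items was known for either critical model. The Wegner and Minami estimates \cite{Wegner,Minami,CGK,APSSS} apply, but they see neither repulsion nor large gaps, and the repulsion estimates of \cite{ESY} concern mean-field matrices.

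Some questions are left open. We do not prove that $F_N$ converges, and we do not treat the Anderson model on $\mathbb Z^d$. For power-law matrices, item \ref{m4} excludes every exponent $\alpha>1$ once $s$ exceeds a power of $\log N$, but it does not determine the tail of the limit points of $F_N$. We have not tried to optimize the exponent $42$.

The proofs view $H$ as a Gaussian deformation of a matrix about whose spectrum almost nothing is known. The a priori bounds come from the Schur complement formula. We remove one row and keep the diagonal resolvent entry as a weight in the error term, a technique used in the variance bounds of Shcherbina \cite{Shcherbina} and, for deformed Wigner matrices, of Dallaporta and F\'evrier \cite{DF}. Item \ref{m2} follows from a lower bound on the density of states that survives an exponential tilt by the number of eigenvalues. The stability under the tilt rests on the rank-one argument of Combes, Germinet and Klein \cite{CGK}. For item \ref{m3}, we open a gap in each of about $s$ independent blocks, at a bounded cost per block. We then carry the gap through all larger scales along real characteristics, which are a dynamical form of subordination \cite{Biane,vSW19}. For item \ref{m4}, adjacent blocks are strongly coupled, and we decouple them by minimizing a regularized log-determinant.

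Section \ref{model} presents the matrices, and Section \ref{prelim} collects standard facts. Section \ref{resolvent} contains the resolvent bounds and the upper bound on gap probabilities. Item \ref{m1} is proved in Section \ref{small}. The lower bounds on gap probabilities occupy Sections \ref{secultra} and \ref{secprbm}, and items \ref{m2}--\ref{m4} are deduced in Section \ref{conclusion}. The minimization argument is given in an appendix.

\section{Presentation of the model}\label{model}

Let $H$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries $(H_{xy})_{x\le y}$ are independent centred Gaussian variables. For $\beta=2$, the real and imaginary parts of an off-diagonal entry are independent and identically distributed. Set $\sigma_{xy}^2:=\E|H_{xy}|^2$. We always assume that, for some constant $A\ge1$:
\begin{enumerate}[label=(H\arabic*),series=hyp]
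\item\label{H1} $A^{-1}\le\sigma_{xx}\le A$ for all $x$;
\item\label{H2} $\sigma_{xy}\ge(AN)^{-1}$ for all $x\ne y$, and $\sum_{y\ne x}\sigma_{xy}^{4/3}\le A$ for all $x$.
\end{enumerate}
When $N=2^n$, let $\mathcal B_r$ be the partition of $\{1,\dots,N\}$ into intervals of length $2^r$. Let $d(x,y)$ be the least $r$ such that $x$ and $y$ belong to the same element of $\mathcal B_r$. Write $|x-y|_N$ for the distance modulo $N$. The two critical models correspond to the following assumptions, each of which implies \ref{H2} after increasing $A$:
\begin{enumerate}[label=(H\arabic*),resume=hyp]
\item\label{H3} $N=2^n$ and $\sigma_{xy}=\sigma_{d(x,y)}$ for $x\ne y$, where $\sigma_1\ge\dots\ge\sigma_n$ and $A^{-1}2^{-r}\le\sigma_r\le A2^{-r}$;
\item\label{H4} $A^{-1}(1+|x-y|)^{-1}\le\sigma_{xy}\le A(1+|x-y|_N)^{-1}$ for all $x,y$.
\end{enumerate}
Assumption \ref{H3} covers the critical ensembles of \cite{FOR} and \cite{vSW18}. Assumption \ref{H4} covers any fixed bandwidth, with free or periodic boundary conditions.

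The constants $c,C>0$ depend only on $A$ and $K$ and may change from line to line. We write $K'$ for the middle half of $K$, and $K^+:=K+[-1,1]$. The number of eigenvalues of $H$ in an interval $I$ is $\NN_I(H)$. For $z=E+i\eta$ with $\eta>0$, set
\[G(z):=(H-z)^{-1},\qquad g(z):=N^{-1}\Tr G(z).\]
A \emph{standard} matrix $W$ has density proportional to $\exp(-\frac\beta4\Tr W^2)$. Its off-diagonal entries have variance $1$ and its diagonal entries have variance $2/\beta$. When $\beta=1$, all Hermitian matrices below are understood to be real.

\section{Preliminary results}\label{prelim}

\subsection{Linear algebra}
Let $H^{(x)}$ be $H$ without its row and column $x$, let $G^{(x)}$ be its resolvent, and let $h_x:=(H_{yx})_{y\ne x}$. The Schur complement formula gives
\begin{equation}\label{schur}
G_{xx}=\frac1{H_{xx}-\omega_x},\qquad \omega_x:=z+h_x^*G^{(x)}h_x,\qquad \Im\omega_x>0,
\end{equation}
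as well as $\Tr G-\Tr G^{(x)}=(G^2)_{xx}/G_{xx}$. Since $|(G^2)_{xx}|\le(G^*G)_{xx}=\eta^{-1}\Im G_{xx}$, we get
\begin{equation}\label{trace}
|\Tr G-\Tr G^{(x)}|\le\frac{\Im G_{xx}}{\eta\,|G_{xx}|}\le\frac1\eta.
\end{equation}
By interlacing, $\NN_I$ changes by at most $1$ if a row and the corresponding column are removed, or if one diagonal entry is modified.

Integrating the imaginary part of \eqref{schur} over $H_{xx}$ yields the Wegner estimate \cite{Wegner}. If each $H_{xx}$ has, given the other entries, a density bounded by $\rho_x$, then
\begin{equation}\label{wegner}
\E\,\NN_I(H)\le|I|\sum_x\rho_x.
\end{equation}

\subsection{Gaussian measures}
Let $v$ be a centred Gaussian variable with standard deviation in $[(2A)^{-1},A]$. For $\Im\omega>0$,
\begin{equation}\label{stieltjes}
|\E(v-\omega)^{-1}|\le C,\qquad\text{and}\qquad \Im\E(v-\omega)^{-1}\ge c_L>0\quad\text{if }|\omega|\le L.
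\end{equation}
The first bound follows from $(v-\omega)^{-1}=i\int_0^\infty e^{-it(v-\omega)}dt$. The second holds because the density of $v$ is bounded below on $[-2L,2L]$.

Let $V$ be a Gaussian matrix of the type described in Section \ref{model}, with arbitrary variances, and let $D$ be a deterministic Hermitian matrix. Applying the Cauchy--Schwarz inequality to the likelihood ratio of $V+D$ with respect to $V$ gives, for every Borel set $\mathcal A$,
\begin{equation}\label{CM}
\PP(V\in\mathcal A)\ge\PP(V+D\in\mathcal A)^2\exp\Big(-\sum_{x,y:\,D_{xy}\ne0}\frac{|D_{xy}|^2}{\E|V_{xy}|^2}\Big).
\end{equation}
We also use the following bound \cite[Theorem 4.1]{Tropp}. If $X$ is an $N\times N$ Hermitian matrix with jointly Gaussian centred entries, then
\begin{equation}\label{tropp}
\PP(\|X\|\ge t)\le2N\exp\big(-t^2/(2\|\E X^2\|)\big).
\end{equation}

\subsection{Dyson Brownian motion and real characteristics}
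Let $(W_t)_{t\ge0}$ be the matrix Brownian motion with $W_1$ standard, and let $H_t:=H_0+W_t$. If $H_0$ has simple spectrum, the eigenvalues of $H_t$ never collide, and there are independent Brownian motions $b_i$ such that \cite[Section 4.3]{AGZ}
\begin{equation}\label{DBM}
d\lambda_i=\sqrt{2/\beta}\,db_i+\sum_{j\ne i}\frac{dt}{\lambda_i-\lambda_j}.
\end{equation}

For any $H_0$ and any real $x_0$ outside its spectrum, a \emph{characteristic} is defined by
\[\dot x_t=-\Tr R_t,\qquad R_t:=(H_t-x_t)^{-1},\]
for as long as $x_t$ stays outside the spectrum of $H_t$. Write $S_k:=\Tr R_t^k$ and $\zeta:=2/\beta-1\in\{0,1\}$. For a Hermitian matrix $B$, one has $dW\,B\,dW=(\Tr B+\zeta B)\,dt$. It\^o's formula then gives $dR=-R\,dW\,R+\zeta R^3dt$, and hence
\begin{equation}\label{ito}
dS_1=-\Tr(R^2dW)+\zeta S_3\,dt,\qquad dS_2=-2\Tr(R^3dW)+(S_2^2+3\zeta S_4)\,dt.
\end{equation}
The quadratic variation of $\Tr(R^kdW)$ is $\frac2\beta S_{2k}\,dt$, and $|S_k|\le S_2^{k/2}$ for $k\ge2$.

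\section{Resolvent bounds}\label{resolvent}

\subsection{Moments of the trace}
The first bound uses nothing about the off-diagonal variances.

\begin{lem}\label{moments}
Let $H$ be a Gaussian matrix as in Section \ref{model}, of any size $N$, assuming only that $(2A)^{-1}\le\sigma_{xx}\le A$. For $k\ge1$, $E\in\R$ and $\eta\ge1/N$, one has $\E|g(z)|^{2k}\le C_k$.
\end{lem}

\begin{proof}
Set $f(w):=w^{k-1}\bar w^k$ and $g_x:=N^{-1}\Tr G^{(x)}$. Then
\[\E|g|^{2k}=\frac1N\sum_x\Big(\E[G_{xx}f(g_x)]+\E\big[G_{xx}(f(g)-f(g_x))\big]\Big).\]
By \eqref{trace}, $|g-g_x|\le\Im G_{xx}/|G_{xx}|\le1$, so
\[|G_{xx}|\,|f(g)-f(g_x)|\le C_k(1+|g_x|)^{2k-2}\,\Im G_{xx}.\]
Neither $g_x$ nor $\omega_x$ depends on $H_{xx}$. Integrating over this entry with \eqref{schur} and \eqref{stieltjes}, we obtain $\E|g|^{2k}\le C_k\E(2+|g|)^{2k-1}$. As $g$ is bounded, H\"older's inequality concludes the proof.
\end{proof}

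\subsection{Upper bound on gap probabilities}

\begin{prop}\label{upper}
Assume \ref{H1} and \ref{H2}. For every interval $I\subset K$,
\[cN|I|\le\E\,\NN_I(H)\le CN|I|,\qquad \PP(\NN_I(H)=0)\le e^{-cN|I|}.\]
\end{prop}

Fix $I$ and $\theta\in[0,1]$. Let $\PP_\theta$ be the law of $H$ reweighted by $e^{-\theta\NN_I(H)}$ and normalized. Given a site $x$, let $\mathbb Q$ be the law of $H^{(x)}$ reweighted by $e^{-\theta\NN_I(H^{(x)})}$ and normalized. Let $\PP'$ be the law under which $H^{(x)}$ has law $\mathbb Q$, while row $x$ is independent of it and has its original law. By interlacing,
\begin{equation}\label{compare}
\PP_\theta\ge e^{-2}\,\PP'.
\end{equation}
The proposition will follow from the tightness of $\omega_x$ under $\PP'$.

\begin{lem}\label{tight}
There is $L_0$, depending only on $A$, such that $\PP'(|h_x^*G^{(x)}(z)h_x|\le L_0)\ge1/2$ whenever $\Im z>0$.
\end{lem}

\begin{proof}
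By interlacing, each $H_{yy}$ with $y\ne x$ has under $\mathbb Q$ a conditional density bounded by $C$, given the other entries. So, if $\omega$ is a function of the other entries with $\Im\omega>0$,
\begin{equation}\label{average}
\E_{\mathbb Q}\Im(H_{yy}-\omega)^{-1}\le C,\qquad \E_{\mathbb Q}|H_{yy}-\omega|^{-2/3}\le C.
\end{equation}
Set $U:=\diag(\sigma_{xy}^{4/3})_{y\ne x}$, so that $\Tr U\le A$, and $M:=U^{1/2}G^{(x)}U^{1/2}$. We first prove a weak $L^1$ bound on $\|M\|$, of the kind used in \cite{AENSS}. For $\epsilon>0$, let
\[M_\epsilon:=(M^{-1}-i\epsilon)^{-1}=U^{1/2}(H^{(x)}-z-i\epsilon U)^{-1}U^{1/2}.\]
The Schur formula and \eqref{average} give $\E_{\mathbb Q}\Tr\Im M_\epsilon\le C\Tr U\le C$. Since $\Im(M^{-1})\le0$, we have $\Im M_\epsilon\ge\epsilon M_\epsilon^*M_\epsilon$. If $\|M\|\ge1/\epsilon$, then $\|M_\epsilon\|\ge1/(2\epsilon)$, and thus $\Tr\Im M_\epsilon\ge1/(4\epsilon)$. By Markov's inequality,
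\begin{equation}\label{weak}
\mathbb Q(\|M\|\ge t)\le C/t,\qquad t>0.
\end{equation}

Now write $h_x=U^{3/4}\xi$, where $\xi$ is a standard Gaussian vector independent of $H^{(x)}$. Then $h_x^*G^{(x)}h_x=\xi^*B\xi$ with $B:=U^{1/4}MU^{1/4}$, and
\[\E_\xi|\xi^*B\xi-\Tr B|^2\le2\|B\|_\HS^2\le2\|M\|^2\Tr U.\]
Moreover, by \eqref{average},
\[\E_{\mathbb Q}|\Tr B|^{2/3}\le\sum_{y\ne x}\sigma_{xy}^{4/3}\,\E_{\mathbb Q}|G^{(x)}_{yy}|^{2/3}\le C.\]
These two bounds and \eqref{weak} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
The upper bound on the mean is \eqref{wegner}. Let $\Re z\in K$ and $0<\Im z\le1$. Under $\PP'$, the entry $H_{xx}$ is independent of $\omega_x$. Hence \eqref{compare}, Lemma \ref{tight} and \eqref{stieltjes} give $\E_\theta\Im G_{xx}(z)\ge c$, uniformly in $x$, $z$, $I$ and $\theta$. Summing over $x$ and applying Stieltjes inversion, we find
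\[\E_\theta\,\NN_I(H)\ge cN|I|,\qquad 0\le\theta\le1.\]
The case $\theta=0$ is the lower bound on the mean. Finally,
\[\PP(\NN_I=0)\le\E e^{-\NN_I}=\exp\Big(-\int_0^1\E_\theta\,\NN_I\,d\theta\Big)\le e^{-cN|I|}.\qedhere\]
\end{proof}

In particular, the denominator of $F_N$ lies between $cN$ and $CN$ for large $N$.

\section{Analysis of small spacings}\label{small}

This section proves item \ref{m1} of Theorem \ref{main}. Set $\tau:=(2AN)^{-2}$. By \ref{H1} and \ref{H2}, we may write $H=H_0+W_\tau$, where $H_0$ is independent of $(W_t)$ and satisfies \ref{H1} and \ref{H2} with $2A$ in place of $A$.

\subsection{Lower bound}
We use the classical comparison of a spacing with a Bessel process. By \eqref{DBM}, the process $X:=\frac{\sqrt\beta}2(\lambda_{i+1}-\lambda_i)$ satisfies
\[dX=db+\frac{\beta}{2X}\,dt-X\sum_{j\ne i,i+1}\frac{dt}{(\lambda_j-\lambda_i)(\lambda_j-\lambda_{i+1})}\]
for some Brownian motion $b$. Each term of the sum is positive. So $X$ stays below the Bessel process of dimension $\beta+1$ driven by $b$ and started at $X_0$. That process has the law of the norm of a Brownian motion in $\R^{\beta+1}$, and $\sqrt\tau$ is of order $1/N$. Therefore, if $\lambda_{i+1}(H_0)-\lambda_i(H_0)\le L/N$ and $s\le1$,
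\begin{equation}\label{bessel}
\PP\big(\lambda_{i+1}(H)-\lambda_i(H)\le s/N\mid H_0\big)\ge c_L\,s^{\beta+1}.
\end{equation}

At most $N|K'|/L+1$ eigenvalues of $H_0$ in $K'$ are followed by a spacing larger than $L/N$. Apply Proposition \ref{upper} to $H_0$ and take $L$ to be a large constant. The expected number of indices $i<N$ with $\lambda_i(H_0)\in K'$ to which \eqref{bessel} applies is then at least $cN$.

For large $N$, one has $\|W_\tau\|\le CN^{-1/2}\le|K|/4$ outside an event of probability $e^{-N}$, and in that case $\lambda_i(H)\in K$ for these indices. The numerator of $F_N(s)$ is thus at least $cN(c_Ls^{\beta+1}-e^{-N})$. This gives the lower bound for $s\ge1/N$.

\subsection{Upper bound}
List the eigenvalues of $H$ in a uniformly random order as $\mu_1,\dots,\mu_N$. Define $a$, $r$, $u_j$ and $X$ by
\[\mu_1=a-\frac rN,\quad \mu_2=a+\frac rN,\quad u_j=N(\mu_j-a)\ \ (j\ge3),\quad X=1+\sum_{j\ge3}\frac1{1+u_j^2}.\]
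Let $\mathcal F$ be the $\sigma$-field generated by $H_0$, $a$ and the $u_j$.

\begin{lem}\label{repulsion}
For $0<s\le1$, one has $\PP(|r|\le s\mid\mathcal F)\le Cs^{\beta+1}X^8\,\PP(|r|\le1\mid\mathcal F)$.
\end{lem}

\begin{proof}
Given $H_0$, the density of $\mu=(\mu_1,\dots,\mu_N)$ is proportional to
\[\prod_{i<j}|\mu_i-\mu_j|^\beta\,e^{-\frac\beta{4\tau}\sum\mu_i^2}\,\mathcal I(\mu),\qquad \mathcal I(\mu):=\int e^{\frac\beta{2\tau}\Tr(O\diag(\mu)O^*H_0)}dO,\]
where $dO$ is the Haar measure of the orthogonal or unitary group. The function $\mathcal I$ is symmetric and convex. As a function of $r$ it is therefore even and convex, hence nondecreasing on $[0,+\infty)$. The conditional density of $|r|$ is proportional to
\[p(r):=r^\beta\,|\Pi(r)|^\beta\,e^{-2\beta A^2r^2}\,\mathcal I(r),\]
where
\[\Pi=\Pi_1\Pi_2,\qquad \Pi_1(r):=\prod_{|u_j|\le2}(u_j^2-r^2),\qquad \Pi_2(r):=\prod_{|u_j|>2}\Big(1-\frac{r^2}{u_j^2}\Big).\]

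Set $r_0:=X^{-1/2}\le1$. On $[0,r_0]$ we have $c\le\Pi_2\le1$, because each $r^2/u_j^2$ in this product is at most $1/4$ and their sum is at most $5/4$. The polynomial $\Pi_1$ has degree at most $10X$. Let $\Pi_*$ be the maximum of $|\Pi_1|$ on $[0,r_0]$. Markov's inequality for polynomials gives $|\Pi_1'|\le200X^2\Pi_*/r_0$ on this interval. So $|\Pi_1|\ge\Pi_*/2$ on some subinterval of length $\ell:=r_0/(400X^2)$, whose right half is contained in $[\ell/2,r_0]$.

If $s\le\ell/2$, the monotonicity of $\mathcal I$ yields
\[\int_0^sp\le s^{\beta+1}\Pi_*^\beta\,\mathcal I(s),\qquad \int_0^1p\ge c\,\ell^{\beta+1}\Pi_*^\beta\,\mathcal I(s).\]
Thus $\int_0^sp\le C(s/\ell)^{\beta+1}\int_0^1p$. This inequality is trivial when $\ell/2<s\le1$. It remains to note that $\ell^{-\beta-1}\le CX^8$.
\end{proof}

By Lemma \ref{repulsion}, the numerator of $F_N(s)$ is at most
\[N(N-1)\,\PP(a\in K^+,\ |r|\le s)\le Cs^{\beta+1}\,N(N-1)\,\E\big[X^8\,\mathbf 1_{a\in K^+,\,|r|\le1}\big].\]
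The last expectation, multiplied by $N(N-1)$, is the expectation of a sum over ordered pairs of eigenvalues. Cover $K^+$ by $CN$ intervals of length $1/N$, and let $E$ be the centre of one of them. We have
\[\Im g(E+i/N)=\sum_j\frac1{1+N^2(\lambda_j-E)^2}.\]
For a pair with $|r|\le1$ and midpoint in this interval, both eigenvalues are within $2/N$ of $E$, and $X\le C(1+|g(E+i/N)|)$. The number of eigenvalues within $2/N$ of $E$ obeys the same bound. Each interval therefore contributes at most $C\,\E(1+|g(E+i/N)|)^{10}$, which is bounded by Lemma \ref{moments}. This completes the proof of item \ref{m1}.

\section{Gap probabilities of the ultrametric ensemble}\label{secultra}

\begin{prop}\label{ultra}
Assume \ref{H1} and \ref{H3}. For $1\le s\le N/(4A^2)$ and every interval $I\subset\R$ of length $s/N$,
\[\PP(\NN_I(H)=0)\ge e^{-Cs}.\]
\end{prop}

Fix $\Delta>0$. For a Hermitian matrix of size $m$, write $S_k(x):=\sum_i(\lambda_i-x)^{-k}$. Call the matrix \emph{$\Lambda$-regular} on a compact interval $J$ if it has no eigenvalue in $J$ and
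\[|S_1(x)|\le\Lambda m,\qquad S_2(x)\le\Lambda m/\Delta,\qquad x\in J.\]
A direct sum of matrices that are $\Lambda$-regular on $J$ is $\Lambda$-regular on $J$. On an interval free of eigenvalues, $S_1$ is increasing and $S_2$ is convex, so it suffices to check the two bounds at the endpoints.

\subsection{Opening a gap in one block}

\begin{lem}\label{opening}
Let $B$ be a Hermitian matrix of size $m$, and let $z=E+i\Delta$. Suppose that $|\Tr(B-z)^{-1}|\le\Lambda_0m$. Then there is a Hermitian matrix $D$ such that $\|D\|_\HS^2\le80\Lambda_0m\Delta^3$ and $B+D$ is $19\Lambda_0$-regular on $[E-\Delta,E+\Delta]$.
\end{lem}

\begin{proof}
The hypothesis implies $\sum_i|\lambda_i-z|^{-2}\le\Lambda_0m/\Delta$. Keep the eigenvectors of $B$, and move every eigenvalue in $(E-2\Delta,E+2\Delta)$ to $E+2\Delta$. At most $5\Lambda_0m\Delta$ eigenvalues are moved, each by at most $4\Delta$. This gives the bound on $D$.

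Let $\tilde\lambda_i$ be the new eigenvalues, and let $|x-E|\le\Delta$. Whether or not $\lambda_i$ was moved, $|\tilde\lambda_i-x|\ge|\lambda_i-z|/3$. Hence $S_2(x)\le9\Lambda_0m/\Delta$. Furthermore,
\[\Big|\frac1{\tilde\lambda_i-x}-\frac1{\lambda_i-z}\Big|\le\frac{|\tilde\lambda_i-\lambda_i|+|x-z|}{|\tilde\lambda_i-x|\,|\lambda_i-z|}\le\frac{18\Delta}{|\lambda_i-z|^2}.\]
Summing over $i$ gives $|S_1(x)|\le19\Lambda_0m$.
\end{proof}

\subsection{Persistence of a gap}

\begin{lem}\label{persistence}
There is an absolute constant $C_0\ge1$ with the following property. Let $H_0$ be a deterministic matrix of size $m$ that is $\Lambda$-regular on $[a,b]$, where $\Lambda\ge1$ and $m\Delta\ge1$. Let $\tau>0$, and suppose that
\[\epsilon:=C_0\sqrt{\Lambda m\tau/\Delta}\le1,\qquad b-a>4\Lambda m\tau.\]
Then, with probability at least $1/2$, the matrix $H_0+W_\tau$ is $(1+\epsilon)\Lambda$-regular on $[a+2\Lambda m\tau,\,b-2\Lambda m\tau]$.
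\end{lem}

\begin{proof}
Set $\Gamma:=\Lambda m/\Delta$. Then $\sqrt{\Gamma\tau}=\epsilon/C_0\le1$ and $\sqrt\Gamma\le\Lambda m$. Run the characteristic $a_t$ started at $a$, and stop it at the first time $T$ when $|S_1|=(1+\epsilon)\Lambda m$, or $S_2=(1+\epsilon)\Gamma$, or $t=\tau$. Up to time $T$ it stays at distance at least $(2\Gamma)^{-1/2}$ from the spectrum, so it is well defined. By \eqref{ito} and the It\^o isometry,
\begin{align*}
\E|S_1(T)-S_1(0)|&\le C(\Gamma\sqrt\tau+\Gamma^{3/2}\tau)\le C\,\epsilon\Lambda m/C_0,\\
\E|S_2(T)-S_2(0)|&\le C(\Gamma^{3/2}\sqrt\tau+\Gamma^2\tau)\le C\,\epsilon\Gamma/C_0,
\end{align*}
where $C$ is absolute. For $C_0$ large enough, Markov's inequality gives $\PP(T<\tau)\le1/4$. The same holds for the characteristic $b_t$ started at $b$.

Suppose that neither is stopped before $\tau$. Each then moves by at most $2\Lambda m\tau$, so $a_t<b_t$ for all $t\le\tau$, and no eigenvalue ever touches $a_t$ or $b_t$. By continuity, $[a_\tau,b_\tau]$ contains no eigenvalue of $H_0+W_\tau$. The required bounds hold at its endpoints, and it contains the interval in the statement.
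\end{proof}

\subsection{Proof of Proposition \ref{ultra}}
Let $m=2^{r_0}$ be the largest power of $2$ not exceeding $N/s$. Then $m\ge2A^2$ and $N/m\le2s$. Put $\sigma_{n+1}:=0$ and $\tau_r:=\sigma_r^2-\sigma_{r+1}^2\in[0,A^24^{-r}]$. Comparing variances, we may write
\[H=H_0+V,\qquad V:=\sum_{r=r_0}^n\sum_{B\in\mathcal B_r}\sqrt{\tau_r}\,W_B.\]
Here the $W_B$ are independent standard matrices supported on $B\times B$. The matrix $H_0$ is independent of them and is a direct sum of independent Gaussian blocks indexed by $\mathcal B_{r_0}$. Its diagonal variances are at least $A^{-2}-2A^2m^{-2}\ge(2A^2)^{-1}$.

Let $E$ be the centre of $I$, and let $\Delta:=\Theta/m$, where $\Theta\ge1$ is a constant to be chosen. By Lemma \ref{moments}, each block of $H_0$ satisfies the hypothesis of Lemma \ref{opening} with probability at least $1/2$, for some $\Lambda_0\ge1$ that does not depend on $\Theta$. So all blocks do with probability at least $2^{-N/m}$. Fix such an $H_0$. Let $D$ be the direct sum of the perturbations given by Lemma \ref{opening}, and set $\Lambda:=19\Lambda_0$.

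We add the terms of $V$ to $H_0+D$ level by level. For $r=r_0,\dots,n$, we apply Lemma \ref{persistence} with $\tau=\tau_r$ to each block of $\mathcal B_r$; there is nothing to do if $\tau_r=0$. As long as the regularity constant is at most $3\Lambda$, level $r$ multiplies it by at most $1+\epsilon_r$ and shortens the interval by at most $\delta_r$ on each side, where
\[\epsilon_r:=C_0A\sqrt{3\Lambda/(2^r\Delta)},\qquad \delta_r:=6\Lambda A^22^{-r}.\]
These quantities satisfy
\[\sum_{r\ge r_0}\epsilon_r\le4C_0A\sqrt{3\Lambda/\Theta},\qquad \sum_{r\ge r_0}\delta_r\le12\Lambda A^2\Delta/\Theta.\]
Choose $\Theta$ so large that the first sum is at most $1$ and the second at most $\Delta/2$. The regularity constant then never exceeds $e\Lambda<3\Lambda$, and the interval always contains $[E-\Delta/2,E+\Delta/2]\supset I$. In particular, the hypotheses of Lemma \ref{persistence} hold at every step.

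There are fewer than $2N/m$ applications of the lemma. Each succeeds with conditional probability at least $1/2$, provided that the previous ones did. Therefore
\[\PP\big(\NN_I(H_0+D+V)=0\mid H_0\big)\ge4^{-N/m}.\]

It remains to remove $D$. On the diagonal blocks of $\mathcal B_{r_0}$, which support $D$, the entries of $V$ have variance at least $\sigma_{r_0}^2\ge(Am)^{-2}$. The sum in \eqref{CM} is thus at most
\[A^2m^2\,\|D\|_\HS^2\le80A^2\Lambda_0\Theta^3\,N/m.\]
Applying \eqref{CM} given $H_0$, and then integrating over $H_0$, we get
\[\PP(\NN_I(H)=0)\ge2^{-N/m}\,16^{-N/m}\,e^{-CN/m}\ge e^{-Cs}.\tag*{\qed}\]

\section{Gap probabilities of power-law random band matrices}\label{secprbm}

Throughout this section, $L:=\log N$.

\begin{prop}\label{prbm}
Assume \ref{H1} and \ref{H4}. For large $N$, for $1\le s\le N$ and for every interval $I\subset\R$ of length $s/N$,
\[\PP(\NN_I(H)=0)\ge e^{-CsL^{42}}.\]
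\end{prop}

The entries joining two adjacent blocks are now of order one, so the perturbation must also act at every scale near the ends of the blocks. It is provided by the following deterministic lemma, whose proof is postponed to Appendix \ref{app}. For $\kappa>0$, set
\[\phi(\lambda):=\tfrac12\log(1+\kappa^2/\lambda^2),\qquad\text{so that}\qquad\int_\R\phi=\pi\kappa.\]

\begin{lem}\label{variational}
Let $Y$ be an invertible Hermitian matrix whose index set is partitioned into $k$ classes, and let $\nu\ge\max(1,\Tr\phi(Y))$. There is a Hermitian matrix $D$, block-diagonal for this partition, such that $M:=(Y+D)^{-1}$ exists and
\[\|D\|_\HS\le2\nu\kappa,\qquad \|M\|\le\frac{3k}\kappa,\qquad \|M\|_\HS^2\le\frac{20k^2\nu}{\kappa^2}.\]
\end{lem}

\subsection{Reduction of the problem}
Let $E$ be the centre of $I$, and let $m:=\lfloor N/s\rfloor$. Partition $\{1,\dots,N\}$ into at most $2s$ intervals, called \emph{blocks}, with lengths in $[m,2m)$. For $x$ in a block $B$, let $q_x\in[1,m]$ be the distance from $x$ to $\mathbb Z\setminus B$, and set $Q:=\diag(q_x)$. Divide each half of each block into \emph{shells} $\{x:2^j\le q_x<2^{j+1}\}$. A block has $k\le CL$ shells, and $\sum_{x\in B}q_x^{-1}\le CL$.

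If $x$ and $y$ are in the same shell, then $1+|x-y|\le\sqrt{q_xq_y}$, so $q_xq_y\sigma_{xy}^2\ge A^{-2}$. If they are in blocks at cyclic distance $j\ge1$, then $|x-y|_N\ge\max(q_x,q_y,(j-1)m)$, so $q_xq_y\sigma_{xy}^2\le Cj^{-2}$.

We may therefore write $H=H_0+V$, with independent Gaussian matrices $H_0$ and $V$, where
\[
\E|V_{xy}|^2=\begin{cases}\sigma_{xy}^2&\text{if $x,y$ are in different blocks},\\ (2A^2q_xq_y)^{-1}&\text{if $x,y$ are in the same shell},\\ 0&\text{otherwise.}\end{cases}
\]
The matrix $H_0$ is a direct sum of independent blocks, and its diagonal variances are at least $(2A^2)^{-1}$. Set
\[Y:=Q^{1/2}(H_0-E)Q^{1/2}=\bigoplus_BY_B,\qquad Z:=Q^{1/2}VQ^{1/2}.\]
If $\|(Y+Z)^{-1}\|\le1$, then $\|(H-E)^{-1}\|\le m\le N/s$, and so $\NN_I(H)=0$. It suffices to bound the probability of this event from below.

\subsection{Perturbation of one block}
Take $\kappa:=L^{10}$. The entry $Y_{xx}$ has a density bounded by $A/q_x$. By \eqref{wegner}, the mean counting measure of the eigenvalues $\lambda_i$ of $Y_B$ has a density bounded by $CL$. Let $\nu:=C_1\kappa L$ and $T:=4\nu\kappa$. If the constant $C_1$ is large enough, Markov's inequality shows that, with probability at least $1/2$,
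\begin{equation}\label{good}
\Tr\phi(Y_B)\le\nu,\qquad \#\{i:|\lambda_i|\le T\}\le C_1LT,\qquad \sum_{|\lambda_i|>1}|\lambda_i|^{-1}\le C_1L^2.
\end{equation}
For the last bound, note that the eigenvalues with $|\lambda_i|>N$ contribute at most $1$.

Assume \eqref{good}. Apply Lemma \ref{variational} to $Y_B$, with the shells as classes, to obtain $D_B$ and $M_B$. By Weyl's inequality, the ordered eigenvalues of $Y_B+D_B$ are within $T/2$ of those of $Y_B$. We treat the indices with $|\lambda_i|>T$ by this comparison and the others by the Cauchy--Schwarz inequality, which gives
\[\Tr|M_B|\le2C_1L^2+(C_1LT)^{1/2}\|M_B\|_\HS\le CL^{5/2}\kappa^{1/2}.\]
In summary,
\begin{equation}\label{block}
\|D_B\|_\HS^2\le CL^{42},\qquad \|M_B\|\le CL^{-9},\qquad \Tr|M_B|\le CL^{15/2}.
\end{equation}

\subsection{Proof of Proposition \ref{prbm}}
With probability at least $2^{-2s}$, all blocks satisfy \eqref{good}. Fix such an $H_0$, and set
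\[D:=\bigoplus_BD_B,\qquad M:=\bigoplus_BM_B,\qquad X:=|M|^{1/2}Z|M|^{1/2}.\]
Split $Z$ into its upper and strictly lower triangular parts, each of which has independent entries. For a unit vector $u$, this gives
\[\E\big\||M|^{1/2}Zu\big\|^2\le2\sum_{x,y}|M|_{xx}\,\E|Z_{xy}|^2\,|u_y|^2\le C\max_B\Tr|M_B|.\]
In the last step we used that $\E|Z_{xy}|^2\le C(1+j)^{-2}$ for $x,y$ in blocks at cyclic distance $j\ge0$. By \eqref{block},
\[\|\E X^2\|\le C\|M\|\max_B\Tr|M_B|\le CL^{-3/2}.\]
For large $N$, \eqref{tropp} now shows that $\|X\|\le1/2$ with probability at least $1/2$. On this event,
\[(Y+D+Z)^{-1}=|M|^{1/2}(\sgn M+X)^{-1}|M|^{1/2}\]
has norm at most $2\|M\|\le1$.

The matrix $D$ is supported on pairs of sites in a common shell, where the entries of $Z$ have variance $(2A^2)^{-1}$. Hence \eqref{CM} and \eqref{block} yield
\[\PP\big(\|(Y+Z)^{-1}\|\le1\mid H_0\big)\ge\tfrac14\exp(-2A^2\|D\|_\HS^2)\ge\tfrac14e^{-CsL^{42}}.\]
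Integrating over $H_0$ concludes the proof.\qed

\section{From gap probabilities to large spacings}\label{conclusion}

We now prove items \ref{m2}--\ref{m4} of Theorem \ref{main}. Let $n(s)$ be the number of indices $i<N$ with $\lambda_i\in K$ and $\lambda_{i+1}-\lambda_i>s/N$. By Proposition \ref{upper}, $1-F_N(s)$ is of the same order as $N^{-1}\E\,n(s)$.

Item \ref{m2} is trivial for $s<2$, so let $2\le s\le N$. For each index counted by $n(s)$ and each $E\in(\lambda_i,\lambda_i+1/N)$, the interval $[E,E+(s-1)/N]$ contains no eigenvalue. These sets of energies are disjoint for distinct indices. Proposition \ref{upper}, applied on a larger compact interval, gives
\[\E\,n(s)\le N\int_{K^+}\PP\big(\NN_{[E,E+(s-1)/N]}=0\big)\,dE\le CNe^{-cs}.\]
This proves item \ref{m2}.

For the lower bounds, let $\gamma:=C_2$ under \ref{H3} and $\gamma:=C_2(\log N)^{42}$ under \ref{H4}. We choose $C_2\ge1$ so that Propositions \ref{ultra} and \ref{prbm} bound the gap probability below by $e^{-\gamma s}$. Let $t:=C_3\gamma s$ with $C_3\ge1$, and assume that $1\le s\le cN/\gamma$, with $c$ so small that these propositions apply and $t/N\le|K|/4$.

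For $E\in K'$, let $\mathcal A_E$ be the event that $[E,E+s/N]$ contains no eigenvalue, while each of $(E-t/N,E)$ and $(E,E+t/N)$ contains at least one. If $C_3$ is large enough, Proposition \ref{upper} gives
\[\PP(\mathcal A_E)\ge e^{-\gamma s}-2e^{-ct}\ge\tfrac12e^{-\gamma s}.\]
On $\mathcal A_E$, the point $E$ lies in an interval $(\lambda_i,\lambda_{i+1})$ that is counted by $n(s)$ and has length at most $2t/N$. Integrating over $E\in K'$, we obtain
\[\frac{2t}N\,\E\,n(s)\ge\frac{|K|}4\,e^{-\gamma s}.\]
Therefore $1-F_N(s)\ge c\,(\gamma s)^{-1}e^{-\gamma s}\ge e^{-C\gamma s}$. This proves items \ref{m3} and \ref{m4}.\qed

\appendix

\section{Opening a gap by a block-diagonal perturbation}\label{app}

\begin{proof}[Proof of Lemma \ref{variational}]
On the space of block-diagonal Hermitian matrices, consider
\[\Phi(D):=\frac{\|D\|_\HS^2}{4\nu\kappa^2}+\Tr\phi(Y+D)\in[0,+\infty].\]
This function is lower semicontinuous and coercive, and $\Phi(0)\le\nu$. Let $D$ be a minimizer. Then
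\[\|D\|_\HS\le2\nu\kappa,\qquad \Tr\phi(Y+D)\le\nu.\]
In particular $M=(Y+D)^{-1}$ exists, and $\Phi$ is smooth near $D$. Set $R:=(Y+D-i\kappa)^{-1}$, so that $\|R\|\le1/\kappa$. We have
\[\Tr\phi(Y+D)=\log|\det(Y+D-i\kappa)|-\log|\det(Y+D)|.\]
The first and second order conditions at the minimum state that, for every block-diagonal Hermitian matrix $B$,
\begin{align}
\Tr(MB)&=\frac{\Tr(DB)}{2\nu\kappa^2}+\Re\Tr(RB),\label{first}\\
\Tr(MBMB)&\ge\Re\Tr(RBRB)-\frac{\|B\|_\HS^2}{2\nu\kappa^2}\ge-\frac{3\|B\|_\HS^2}{2\kappa^2}.\label{second}
\end{align}

Let $u$ and $v$ be unit vectors supported on two different classes. Taking $B=uu^*$ in \eqref{first} gives $|u^*Mu|\le2/\kappa$, and the same holds for $v$. Taking $B=uu^*-vv^*$ in \eqref{second} gives
\[2|u^*Mv|^2\le(u^*Mu)^2+(v^*Mv)^2+\frac3{\kappa^2}\le\frac{11}{\kappa^2}.\]
So each of the $k^2$ blocks of $M$ has norm at most $3/\kappa$, and $\|M\|\le3k/\kappa$.

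Finally, for every eigenvalue $\lambda$ of $Y+D$, the number $w:=\kappa^2/\lambda^2$ is at most $9k^2$. Hence
\[2\phi(\lambda)=\log(1+w)\ge\frac w{1+w}\ge\frac w{10k^2}.\]
Summing over the eigenvalues yields $\kappa^2\|M\|_\HS^2\le20k^2\nu$.
\end{proof}

\end{document}
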